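\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[margin=1.2in]{geometry}

\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}
\newtheorem{icor}[ithm]{Corollary}
\newtheorem{idefn}[ithm]{Definition}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{defn}[lem]{Definition}

\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\bT}{\mathbb T}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\eps}{\varepsilon}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\Gr}{\overline{\operatorname{Gr}}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tr}{\operatorname{Tr}}
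\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\conv}{\operatorname{conv}}

\begin{document}

\title[Finite multiplicity of Hecke eigendistributions]{Finite multiplicity of Hecke eigendistributions for curves over $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A basic fact about automorphic forms over a global field is that those of given level and given eigenvalues form a finite-dimensional space. For a curve over a $p$-adic field, automorphic forms are replaced by Hecke-finite distributions on the stack of $G$-bundles. We prove the following results for every split semisimple group $G$, every curve and every level.
\begin{itemize}
\item The quotient of the Schwartz space of half-densities by an ideal of finite codimension in the Hecke algebra is finitely generated over the group that changes the level structure. In particular, in the unramified case all Hecke eigenspaces of distributions are finite-dimensional.
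\item Hecke-finite distributions have wave front set in the global nilpotent cone. In particular, unramified ones are locally constant on the very stable locus.
\end{itemize}
The first result solves the finite multiplicity problem of the analytic Langlands program over $p$-adic fields. The second is a $p$-adic counterpart of Laumon's conjecture on Hecke eigensheaves.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $C$ be a smooth projective geometrically connected curve over a non-Archimedean local field $F$ of characteristic zero, and let $G$ be a split connected semisimple group over $F$. For a divisor $A\ge 0$ on $C$, let $\Bun_{G,A}$ be the stack of $G$-bundles trivialized along $A$. Let $G_A$ be the group of maps from the scheme $A$ to $G$. It acts smoothly on the Schwartz space $\cS$ of half-densities on $\Bun_{G,A}$ (see \S\ref{ss:charts}).

Fix a dense open subset $C^\circ\subset C\setminus A$ with an \'etale function $u:C^\circ\to\mathbb A^1$. It may be as small as we like. A closed point $x\in C^\circ$ and a cocharacter $\mu$ of $G$ define a Hecke operator $H^\mu_x$ on $\cS$ (see \S\ref{ss:hecke}). These operators generate a commutative algebra $\bT$, which commutes with $G_A$. We call a distribution $\varphi\in\cS^*$ \emph{Hecke-finite} if $\dim\bT\varphi<\infty$.

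\subsection{Finite multiplicity}
The analytic Langlands program \cite{EFK1,EFK3,BK2} seeks to describe the joint spectrum of the Hecke operators, and predicts that its points have finite multiplicity. For square-integrable functions this would follow from the compactness conjecture of \cite{EFK1}, which is known for $\mathrm{PGL}_2$ \cite{EFK2,Pol}. We prove finite multiplicity for all $G$ and all levels, with no integrability or growth condition.

\begin{ithm}[see \S\ref{s:fin}]\label{t:mult}
Let $I\subset\bT$ be an ideal of finite codimension. Then $\cS/I\cS$ is a finitely generated representation of $G_A$. Consequently:
\begin{enumerate}[(i)]
\item $\dim\Hom_{G_A}(\cS/I\cS,\pi)<\infty$ for every admissible representation $\pi$ of $G_A$;
\item if $A=0$, the distributions annihilated by $I$ form a finite-dimensional space.
\end{enumerate}
\end{ithm}

The case of parabolic bundles is obtained by taking $A$ reduced and $\pi$ a principal series. Non-reduced $A$ corresponds to wild ramification.

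The proof uses a condition weaker than Hecke-finiteness. For a finite extension $K/F$, let $X_K\subset C^\circ(K)$ be the open set of points that generate $K$ over $F$.

\begin{idefn}
A linear map $\Phi$ from $\cS$ to a complex vector space is \emph{Hecke-lisse} if, for all $K$ and $\mu$, the map $x\mapsto\Phi\circ H^\mu_x$ is locally constant on $X_K$.
\end{idefn}

\begin{ithm}[see \S\ref{s:fin}]\label{t:fg}
There is a subalgebra $\bT_0\subset\bT$, generated by $\operatorname{rk}G$ Hecke operators at one point, with the following property. If $Q$ is a quotient of the $\bT[G_A]$-module $\cS$ and the projection $\cS\to Q$ is Hecke-lisse, then $Q$ is finitely generated over $\bT_0[G_A]$.
\end{ithm}

\subsection{Wave front set of Hecke-finite distributions}
A cotangent vector to $\Bun_{G,A}$ at a bundle $E$ is a Higgs field $\theta\in H^0(C,\fg_E\otimes\omega_C(A))$. The nilpotent Higgs fields form the \emph{global nilpotent cone} $\cN$.

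\begin{ithm}[see \S\ref{s:wf}]\label{t:wf}
Every Hecke-lisse map $\Phi$ satisfies $WF(\Phi)\subset\cN$. In particular, this holds for Hecke-finite distributions.
\end{ithm}

\subsection{Applications}
The following corollaries are proved in \S\ref{s:app}. Recall that a bundle is \emph{very stable} if it has no non-zero nilpotent Higgs field.

\begin{icor}\label{c:smooth}
Let $A=0$. Every Hecke-finite distribution is a locally constant half-density on the very stable locus.
\end{icor}

Suppose that $A=0$ and that the genus is at least $2$. Call a measurable half-density $\varphi$ on the stable locus an \emph{eigenfunction} with eigenvalue $\beta$ if
\[
\int\varphi\cdot H^\mu_xf=\beta(x,\mu)\int\varphi\cdot f,
\]
with absolute convergence, for all $x,\mu$ and all test half-densities $f$ supported on the stable locus. Whenever the Hecke operators are bounded on $L^2$, this includes the joint eigenvectors of their adjoints.

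\begin{icor}\label{c:meas}
The eigenfunctions with a given eigenvalue form a finite-dimensional space. On the very stable locus, each of them agrees almost everywhere with a locally constant half-density.
\end{icor}

We do not prove that the Hecke operators are bounded or compact on $L^2$, and our results do not depend on this. The last corollary, for arbitrary genus and level, compares our two finiteness conditions.

\begin{icor}\label{c:dense}
Let $\pi$ be an admissible representation of $G_A$. Every Hecke-lisse element of $\Hom_{G_A}(\cS,\pi)$ is a weak limit of Hecke-finite ones.
\end{icor}

\subsection{Related results}
Theorem \ref{t:mult} is the analog of Harish-Chandra's finiteness theorem for automorphic forms \cite{HC}. Over a finite field, a bounded family of bundles has finitely many rational points, so the only difficulty lies in the cusps. Over $F$ such a family already carries an infinite-dimensional space of test functions in general.

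The Hecke operators considered here were constructed in \cite{BK1,EFK1,BKPW}. For $\mathrm{PGL}_2$ with parabolic structures, compactness on $L^2$ was proved by Etingof, Frenkel and Kazhdan in genus zero \cite{EFK2}, and recently by Polishchuk in every genus \cite{Pol}. It implies finite multiplicity of the non-zero eigenvalues in $L^2$. For general $G$, with $C=\mathbb P^1$ and $A=0+\infty$, Braverman and Kazhdan \cite{BK3} proved a multiplicity one theorem for square-integrable representations. Smoothness of Schwartz densities on the very stable locus is studied in rank two in \cite{BKP}. We know of no earlier finiteness theorem for eigendistributions on a general curve, even for $\mathrm{PGL}_2$.

For constructible sheaves, the counterpart of Theorem \ref{t:wf} is due to Arinkin, Gaitsgory, Kazhdan, Raskin, Rozenblyum and Varshavsky \cite[\S14.4]{AGKRRV}. From them we take the term Hecke-lisse, and the idea of modifying a Higgs bundle along an extremal cocharacter of the center of a Levi subgroup. The residue computation in \S\ref{ss:away} goes back to Nadler and Yun \cite{NY}.

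On a $p$-adic group, distributions finite under the Bernstein center have nilpotent wave front set, by a theorem of Aizenbud, Gourevitch and Sayag \cite{AGS}. Like \cite{How} and \cite[\S5]{AGS}, we localize in balls of frequencies whose radius is a fractional power of their distance from the origin. Corollary \ref{c:dense} uses the Artin--Rees argument of \cite[\S4]{AGS}.

\subsection{Tools developed in this paper}
We pass from wave front sets to finiteness by the following criterion. It is a non-linear version of the argument behind Howe's finiteness theorem \cite{How}.

\begin{ithm}[see \S\ref{ss:crit}]\label{t:crit}
Let a group $\Gamma$ act by analytic automorphisms on an $F$-analytic manifold $Y$. Let $\Phi$ be a $\Gamma$-equivariant map from the space of test half-densities on $Y$ to a representation of $\Gamma$. Suppose that
\begin{enumerate}[(a)]
\item $Y=\Gamma\Omega$ for a compact set $\Omega$;
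\item for every $\xi\in WF(\Phi)$, the closure of $\Gamma\xi$ in $T^*Y$ meets the zero section.
\end{enumerate}
Then the image of $\Phi$ is finitely generated over $\Gamma$.
\end{ithm}

We also prove a $p$-adic regularity statement for Radon transforms (Proposition \ref{p:radon}). Its hypothesis is the local form of the Bolker condition of \cite{GS}.

\subsection{Idea of the proof}
\subsubsection{Sketch of the proof of Theorem \ref{t:wf}}
A Hecke-lisse map annihilates the images of the high Fourier coefficients of $x\mapsto H^\mu_x$. Given a non-nilpotent Higgs field, we choose $K$ and $\mu$ so that the corresponding oscillatory integral has exactly one critical point, and satisfies a non-degeneracy condition there. Then every test function that oscillates fast enough in the direction of the Higgs field is annihilated.

\subsubsection{Sketch of the proof of Theorem \ref{t:fg}}
The Hecke operators at one point generate $\cS$ from a bounded part of the stack. We choose this part so that its space of $F$-points is quasi-compact, and so that every nilpotent Higgs bundle degenerates within it to a bundle with zero Higgs field. Theorems \ref{t:wf} and \ref{t:crit} then apply. The bounded parts that we use are of the kind introduced by Drinfeld and Gaitsgory \cite{DG}.

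\subsection{Structure of the paper}
\S\ref{s:prel} fixes notation and states the known facts that we use. \S\ref{s:micro} contains the microlocal analysis and the proof of Theorem \ref{t:crit}. Theorem \ref{t:wf} is proved in \S\ref{s:wf}, Theorems \ref{t:mult} and \ref{t:fg} in \S\ref{s:fin}, and the corollaries in \S\ref{s:app}.

\section{Preliminaries}\label{s:prel}

\subsection{Conventions}
\begin{itemize}
\item $\cO$ is the ring of integers of $F$, $\varpi$ is a uniformizer, and $\psi$ is a character of $F$ trivial on $\cO$ but not on $\varpi^{-1}\cO$. We give $F^n$ the maximum norm. Radii of balls lie in $|F^\times|$.
\item Manifolds are Hausdorff, and analytic means locally analytic. Test functions are locally constant and compactly supported. We often use one letter for an algebraic space and for its set of $F$-points.
\item The bound implicit in ``$|\lambda|\gg0$'' is uniform in the parameters that range over the indicated neighborhoods.
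\item We fix a split maximal torus $T\subset G$ and a Borel subgroup containing it. $W$ is the Weyl group, and $\rho$ is the half-sum of the positive coroots. We write $\nu'\le\nu$ if $\nu-\nu'$ is a non-negative real combination of positive coroots.
\item $(\,,)$ is the Killing form. It is integral and positive definite on $X_*(T)$.
\end{itemize}

For $\mu\in X_*(T)$, let $\Gr^\mu$ be the closure of the $G[[t]]$-orbit of $t^\mu$ in the affine Grassmannian. We need the following standard fact.

\begin{lem}[{\cite[\S3]{MV}}]\label{l:MV}
Let $TU$ be any Borel subgroup containing $T$, and let $K\supset F$ be a field. Every point of $\Gr^\mu(K)$ is represented by an element $nt^{\mu'}$, with $n\in U(K((t)))$ and $\mu'\in X_*(T)\cap\conv(W\mu)$. If $\mu$ is antidominant for $U$ and $\mu'=\mu$, then the point is $t^\mu$.
\end{lem}

\subsection{Charts and the Schwartz space}\label{ss:charts}
Fix a faithful representation $V$ of $G$ and a closed point $\infty\notin C^\circ$. Let $\cU\subset\Bun_G$ be a quasi-compact open substack. Let $D$ be a multiple of $\infty$ so large that
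\begin{equation}\label{e:rigid}
\Hom(V_E,V_{E'}(-D))=0\quad\text{for all geometric points }E,E'\text{ of }\cU.
\end{equation}
The \emph{chart} $Y=Y_{\cU,D}$ classifies bundles $E\in\cU$ together with trivializations of $E|_A$ and of $V_E|_D$. It is a torsor over $\cU$ under a smooth unimodular group with group of points
\[
\Gamma=G_A\times L_D,\qquad L_D=\mathrm{GL}(V\otimes\cO_D).
\]

A chart is a smooth separated algebraic space, so its $F$-points form a manifold. Indeed, \eqref{e:rigid} rules out automorphisms. Next, suppose that a generic isomorphism of two families over a discrete valuation ring had a pole along the special fiber. Its leading term would vanish on $D$, contradicting \eqref{e:rigid}.

Let $\cS(Y)$ be the space of test half-densities on $Y$. Then
\[
\cS=\varinjlim\cS(Y)_{L_D}.
\]
The transition maps are extension by zero when $\cU$ grows, and integration along the fibers when $D$ grows. Since vector bundles on $D$ are trivial, this is the space defined in \cite[\S2]{BK3}. A linear map $\Phi$ on $\cS$ gives a map $\Phi_Y$ on each $\cS(Y)$. By $WF(\Phi)\subset\cN$ we mean that $WF(\Phi_Y)\subset\cN$ for every chart.

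The covectors at $y\in Y$ that vanish on the $L_D$-orbit are identified with the Higgs fields on the bundle $E$ of $y$, by Serre duality. We normalize this as follows. For $x\in X_K$, the completed local ring at $x$ is $K[[t]]$, where $t=u-u(x)$. Let $e$ be a trivialization of $E$ over it. For $h\in G(K((t)))$, the \emph{modification with frame $eh$} is the bundle that equals $E$ away from $x$ and is trivialized by $eh$ at $x$. For $a\in\fg(K((t)))$, the frame $e(1+\eps a)$ gives a tangent vector $\partial_a$. If $\theta=\vartheta\,dt$ in the frame $e$, then
\begin{equation}\label{e:serre}
\langle\theta,\partial_a\rangle=\Tr_{K/F}\Res\,(\vartheta,a)\,dt .
\end{equation}

\subsection{Hecke operators}\label{ss:hecke}
We regard $X_K$ as the set of $F$-points of an open subvariety of the Weil restriction of $C^\circ_K$. The Hecke correspondence $Z=Z^\mu_K$ classifies $x\in X_K$, two bundles $y,y'$ with trivializations on $A$ and $D$ as above, and an isomorphism between them away from $x$. We require that frames $e$ of $y$ and $e'$ of $y'$, at each geometric point of $x$, satisfy $e=e'h$ with $h\in\Gr^\mu$. Put
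\[
p(z)=y,\qquad p'(z)=y',\qquad q(z)=(x,y').
\]
The maps $(x,p)$ and $q$ are proper and \'etale locally trivial. Their fibers are forms of products of Schubert varieties. They are smooth on the \emph{open stratum}, where $h$ lies in the orbit of $t^\mu$. We always take charts large enough to contain the bounded families of modifications under discussion.

The operator $H^\mu_x$ is pull-back by $p'$ followed by integration along $p$, with $x$ fixed. The fiber measure comes from the Beilinson--Drinfeld isomorphism between $p'^*|\omega|^{1/2}$ and $p^*|\omega|^{1/2}\otimes|\omega_{Z/X_K\times Y}|$, in which $\omega_C$ is trivialized by $du$. The measure is finite because Schubert varieties are Gorenstein with rational singularities. For these facts, and for commutativity, see \cite{BK1}, \cite[Theorem 1.1]{EFK1}, \cite[\S5]{BK2}, \cite{BKPW} and \cite[\S1.2]{BK3}.

We use the following local form of this definition. Let $O$ be a small neighborhood of a point of $X_K\times Y$. For $(x,y)\in O$, restrict the bundle $y$ to a large infinitesimal neighborhood of $x$, with coordinate $t=u-u(x)$. Identify these restrictions with each other, analytically in $(x,y)$. This identifies the part of $Z$ over $O$ with $O\times\Sigma$, where $\Sigma$ is the fiber. After trivializing half-densities,
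\begin{equation}\label{e:kernel}
H^\mu_xf(y)=\int_\Sigma\kappa(x,y,m)\,f(p'(x,y,m))\,dm .
\end{equation}
Here $\kappa$ is positive and locally constant. The measure $dm$ is finite, and is given by a locally constant positive density on the open stratum of $\Sigma$.

\begin{lem}\label{l:lisse}
If $I\subset\bT$ is an ideal of finite codimension, then the projection $\cS\to\cS/I\cS$ is Hecke-lisse. Hence Hecke-finite distributions are Hecke-lisse.
\end{lem}

\begin{proof}
By \eqref{e:kernel} and the properness of $q$, the map $x\mapsto H^\mu_xf$ is locally constant for each $f\in\cS$. The image of $\bT$ in $\operatorname{End}(\cS/I\cS)$ is finite-dimensional, so its elements are determined by their values on finitely many vectors.
\end{proof}

\subsection{Harder--Narasimhan types}\label{ss:HN}
Let $P$ be a standard parabolic subgroup with Levi subgroup $M$. The \emph{slope} of a $P$-bundle $E_P$ is the rational central cocharacter $\operatorname{sl}(E_P)$ of $M$ such that $\langle\chi,\operatorname{sl}(E_P)\rangle=\deg\chi_*E_P$ for all characters $\chi$ of $P$. We use the following facts, for which see \cite{Beh,Sch,RR}.
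\begin{enumerate}[(1)]
\item A $G$-bundle $E$ has a unique reduction $E_P$ whose Levi bundle is semistable and whose slope is dominant with centralizer $M$. This \emph{canonical} reduction is defined over the field of definition of $E$. Its slope $\nu(E)$ is the \emph{type} of $E$.
\item Every reduction of $E$ to a standard parabolic has slope $\le\nu(E)$. For the parabolic $P$ of (1), only the canonical reduction has slope $\nu(E)$.
\item The set of types is closed and discrete. The bundles of type $\le\nu$ form a quasi-compact open substack $\Bun^{\le\nu}$.
\item The type is compatible with extension of the structure group, since the characteristic is zero. In particular, the Harder--Narasimhan slopes of an associated vector bundle are the values of the weights on the type.
\end{enumerate}

\section{Wave front sets and the proof of Theorem \ref{t:crit}}\label{s:micro}

In this section a \emph{distribution} is a linear map from test functions to an arbitrary complex vector space. We follow Heifetz \cite{Hef}, and give proofs because we need the vector-valued case.

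\subsection{Wave packets}
For a ball $B\subset F^n$ and $\zeta\in F^n$, put $w_{B,\zeta}=1_B\,\psi(\langle\zeta,\cdot\rangle)$.

\begin{defn}
A distribution $\Phi$ on an open subset of $F^n$ is \emph{smooth at} $(y_0,\xi_0)$, where $\xi_0\ne0$, if there are balls $B\ni y_0$ and $\Xi\ni\xi_0$ such that $\Phi(w_{B,\lambda\xi})=0$ for $\xi\in\Xi$ and $|\lambda|\gg0$. The non-zero covectors at which $\Phi$ is not smooth form $WF(\Phi)$.
\end{defn}

Let $r_\lambda$ be the least radius that is at least $|\lambda|^{-2/3}$.

\begin{lem}\label{l:lin}
Let $B$ and $\Xi$ be balls, let $S:B\times\Xi\to F$ be analytic, and let $a$ be a test function on $B$. For $s\in\Xi$ and $|\lambda|\gg0$ the following hold.
\begin{enumerate}[(i)]
\item If $B'\subset B$ is the ball of radius $r_\lambda$ around $y$, then $1_{B'}\psi(\lambda S(\cdot,s))$ is a non-zero multiple of $w_{B',\lambda d_yS(y,s)}$.
\item The function $a\,\psi(\lambda S(\cdot,s))$ is a linear combination of functions $w_{B,\zeta}$ such that $|\zeta-\lambda d_yS(y,s)|\le|\lambda|^{2/3}$ for some $y\in\operatorname{supp}a$.
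\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from Taylor's formula, since $|\lambda|r_\lambda^2\to0$. For (ii), cut $\operatorname{supp}a$ into balls $B'$ of radius $r_\lambda$. The function $a$ is constant on each of them, and $1_{B'}$ is a combination of the $w_{B,\zeta}$ with $|\zeta|\le r_\lambda^{-1}$.
\end{proof}

Part (ii) gives the following corollary at once.

\begin{cor}\label{c:phase}
Let $\Phi$ be smooth at $(y_0,\xi_0)$, and let $S$ be analytic near $(y_0,s_0)$ with $d_yS(y_0,s_0)=\xi_0$. Then there are neighborhoods $B\ni y_0$ and $\Xi\ni s_0$ such that, for every test function $a$ on $B$,
\[
\Phi\bigl(a\,\psi(\lambda S(\cdot,s))\bigr)=0\qquad\text{for }s\in\Xi,\ |\lambda|\gg0 .
\]
\end{cor}

Thus $WF(\Phi)$ is independent of coordinates, and is unchanged when $\Phi$ is multiplied by a nowhere vanishing locally constant function. So it is defined on manifolds, and for half-densities. For a submersion $p$, put $p^*\Phi=\Phi\circ p_*$, where $p_*$ is integration along the fibers against a locally constant positive density.

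\begin{lem}\label{l:basic}\
\begin{enumerate}[(i)]
\item If $p^*\Phi$ is smooth at $(z,p^*\xi)$, then $\Phi$ is smooth at $(p(z),\xi)$.
\item If $\Phi$ is invariant under an analytic group, then the covectors in $WF(\Phi)$ vanish on the tangent spaces of the orbits.
\item If $\Phi$ is scalar-valued and $WF(\Phi)$ has no covector at $y$, then $\Phi$ is locally constant near $y$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), use coordinates in which $p$ is a projection. For (ii), suppose that $\xi_0$ is non-zero on the direction of a one-parameter subgroup. Choose coordinates in which this subgroup acts by translations. For $\xi$ near $\xi_0$ and $|\lambda|\gg0$, small translations act on $w_{B,\lambda\xi}$ by a non-trivial character, so $\Phi$ annihilates it. For (iii), Corollary \ref{c:phase} and the compactness of the unit sphere give a ball $B\ni y$ such that $\Phi(w_{B,\zeta})=0$ for all large $\zeta$.
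\end{proof}

\subsection{Proof of Theorem \ref{t:crit}}\label{ss:crit}
Enlarge $\Omega$ to a finite disjoint union of coordinate balls $B_i$. The coordinates trivialize half-densities and give a norm on $T^*\Omega$. Let $Q_R$ be the subrepresentation generated by the vectors $\Phi(w_{B_i,\zeta})$ with $|\zeta|<R$. Up to scalars there are finitely many such vectors. By (a), the union of the $Q_R$ is the image of $\Phi$. Since the norm is discrete, it suffices to show that
\begin{equation}\label{e:descent}
\Phi(w_{B_i,\zeta})\in Q_{|\zeta|}\quad\text{for all large }\zeta .
\end{equation}

We claim that every $(y_0,\xi_0)\in T^*\Omega$ with $|\xi_0|=1$ has a neighborhood $B\times\Xi$ such that, for every test function $a$ on $B$,
\[
\Phi\bigl(a\,\psi(\lambda\langle\xi,\cdot\rangle)\bigr)\in Q_{|\lambda|}\qquad\text{for }\xi\in\Xi,\ |\lambda|\gg0 .
\]
Outside $WF(\Phi)$ this follows from Corollary \ref{c:phase}. At a point of $WF(\Phi)$, conditions (a) and (b) give $\gamma\in\Gamma$ and $j$ with $\gamma y_0\in B_j$ and $|\gamma\xi_0|\le|\varpi|$. Choose $B\times\Xi$ on which both properties persist. Then $\gamma$ carries our function to $a'\psi(\lambda S(\cdot,\xi))$, where $a'$ is a fixed test function on $\gamma B\subset B_j$, and $S(y,\xi)=\langle\xi,\gamma^{-1}y\rangle$ on $\gamma B$. We have $|d_yS|\le|\varpi|$ there. By Lemma \ref{l:lin}(ii), the new function is a combination of the $w_{B_j,\zeta}$ with $|\zeta|<|\lambda|$. This proves the claim.

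By compactness, we can cut $B_i$ and the unit sphere into finitely many balls so small that each product of two pieces lies in one of these neighborhoods. Summing over the pieces of $B_i$ gives \eqref{e:descent}. \qed

\subsection{Regularity for Radon transforms}

\begin{lem}\label{l:int}
Let $h$ be an $F$-valued function on a ball $\Xi$ of radius $r$, and let $\ell\neq0$ be a linear form such that
\[
|h(s)-h(s')-\ell(s-s')|\le|\varpi|\,|\ell|\,|s-s'|\qquad\text{on }\Xi.
\]
If $|\ell|r\le1$, then $\psi\circ h$ is constant. Otherwise $\int_\Xi\psi(h(s))\,ds=0$.
\end{lem}

\begin{proof}
The first assertion is clear. In the second case, cut $\Xi$ into balls of radius $|\varpi\ell|^{-1}$. On each of them, $\psi\circ h$ is a constant times a non-constant additive character.
\end{proof}

\begin{lem}\label{l:detect}
Let $S$ be analytic near $(y_0,s_0)$, with $\xi_0:=d_yS(y_0,s_0)\ne0$. Assume that $s\mapsto d_yS(y_0,s)$ is a submersion at $s_0$. Suppose that $y_0$ has arbitrarily small compact open neighborhoods $B$ such that $\Phi(1_B\psi(\lambda S(\cdot,s)))=0$ for $s$ near $s_0$ and $|\lambda|\gg0$. Then $\Phi$ is smooth at $(y_0,\xi_0)$.
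\end{lem}

\begin{proof}
Restrict $s$ to an affine subspace and change coordinates, so that the matrix $\partial_y\partial_sS(y_0,s_0)$ is the identity. Take $B$ and a ball $\Xi\ni s_0$ on which the hypothesis holds, so small that
\[
|S(y,s)-S(y_1,s)-S(y,s')+S(y_1,s')-\langle s-s',y-y_1\rangle|\le|\varpi|\,|y-y_1|\,|s-s'|
\]
for $y,y_1\in B$ and $s,s'\in\Xi$. Fix $(y_1,s_1)\in B\times\Xi$, and average the function
\[
y\mapsto1_B(y)\,\psi\bigl(\lambda S(y,s)-\lambda S(y_1,s)\bigr)
\]
over the ball $|s-s_1|\le(|\lambda|r_\lambda)^{-1}$. For $|\lambda|\gg0$ this ball lies in $\Xi$, so the average is a finite combination of functions annihilated by $\Phi$.

Apply Lemma \ref{l:int} with $\ell=\lambda(y-y_1)$. It shows that the average is a non-zero multiple of $1_{B'}\psi(\lambda S(\cdot,s_1))$, where $B'$ is the ball of radius $r_\lambda$ around $y_1$. By Lemma \ref{l:lin}(i), $\Phi(w_{B',\lambda\xi})=0$ for $\xi=d_yS(y_1,s_1)$. By the inverse function theorem, the pairs $(y_1,\xi)$ so obtained cover a product of balls $B_1\times\Xi_1$ around $(y_0,\xi_0)$. It remains to sum over the balls $B'\subset B_1$.
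\end{proof}

Let $p:Z\to Y$ and $q:Z\to Y'$ be submersions of manifolds. Let $\xi_0,\eta_0$ be covectors with $p^*\xi_0=q^*\eta_0\ne0$ at a point $z_0$. Fix coordinates on $Y'$ and put $\sigma=\langle\eta_0,q(\cdot)\rangle$. The restriction of $d\sigma$ to $\ker dp$ is a section of $(\ker dp)^*$ that vanishes at $z_0$. We call $z_0$ \emph{non-degenerate} if this section has non-zero derivative along every non-zero vector in $\ker d_{z_0}q$.

\begin{prop}\label{p:radon}
Let $z_0$ be non-degenerate, and let $\Phi$ be a distribution on $Y$. Suppose that $q_*(1_B\,p^*\Phi)$ is smooth at $\eta_0$ for all small compact open neighborhoods $B$ of $z_0$. Then $\Phi$ is smooth at $\xi_0$.
\end{prop}

\begin{proof}
Choose coordinates $z=(y,v)$ with $p(z)=y$, and put
\[
S(z;\eta,v')=\langle\eta,q(y,v+v')\rangle .
\]
Let $B$ be a small product of balls. Then $1_B\,p^*\Phi$ is invariant under small translations in $v$, so its value on $\psi(\lambda S(\cdot;\eta,v'))$ does not depend on small $v'$. By Corollary \ref{c:phase}, this value is zero for $v'=0$, $\eta$ near $\eta_0$ and $|\lambda|\gg0$, provided that we first cut off to the preimage of a small neighborhood $B'$ of $q(z_0)$. We now remove the need for this cut-off.

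First we check that $(\eta,v')\mapsto d_zS(z_0;\eta,v')$ is a submersion at $(\eta_0,0)$. A vector $b\in T_{z_0}Z$ annihilated by the derivatives in $\eta$ lies in $\ker dq$. If it is also annihilated by the derivatives in $v'$, then $b=0$ by non-degeneracy.

Now fix $B$ and a sufficiently small ball $B'$, and put $B''=B\cap q^{-1}(B')$. This is a compact open neighborhood of $z_0$, so it is also invariant under all sufficiently small translations in $v$. Therefore
\[
(p^*\Phi)\bigl(1_{B''}\psi(\lambda S(\cdot;\eta,v'))\bigr)=\bigl(q_*(1_B\,p^*\Phi)\bigr)(w_{B',\lambda\eta})=0
\]
for $(\eta,v')$ near $(\eta_0,0)$ and $|\lambda|\gg0$. The sets $B''$ are arbitrarily small. By Lemma \ref{l:detect}, $p^*\Phi$ is smooth at $(z_0,p^*\xi_0)$, and Lemma \ref{l:basic}(i) finishes the proof.
\end{proof}

\section{Wave front set of Hecke-lisse maps and the proof of Theorem \ref{t:wf}}\label{s:wf}

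Throughout this section, $y_0$ is a point of a chart $Y$, with bundle $E$, and $\theta$ is a non-nilpotent Higgs field on $E$.

\subsection{Choice of the modification}

\begin{lem}\label{l:point}
Let $\widetilde C\to C^\circ$ be \'etale, with $\widetilde C\neq\emptyset$. Then for some $K$ there is a point of $X_K$ that lifts to $\widetilde C(K)$.
\end{lem}

\begin{proof}
Choose $K$ with $\widetilde C(K)\ne\emptyset$. The image of $\widetilde C(K)$ is open in $C(K)$. So it is not covered by the finitely many sets $C(K')$ with $F\subset K'\subsetneq K$.
\end{proof}

\begin{lem}\label{l:normal}
There exist a field $K$, a point $x_0\in X_K$, a frame $e_0$ of $E$ at $x_0$, a cocharacter $\mu\in X_*(T)$ with centralizer $M$, and a Borel subgroup $TU$ for which $\mu$ is antidominant, with the following properties. In the frame $e_0$ we have $\theta=\vartheta\,dt$, where $\vartheta\in(\ft+\fu\cap\fm)(K[[t]])$. The $\ft$-component $\vartheta_0$ of $\vartheta(0)$ satisfies:
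\begin{enumerate}[(i)]
\item $\alpha(\vartheta_0)\ne0$ for the roots $\alpha$ outside $M$;
\item $(\vartheta_0,\mu)\ne0$;
\item $(\vartheta_0,\mu')\ne(\vartheta_0,\mu)$ for all cocharacters $\mu'\ne\mu$ in $\conv(W\mu)$.
\end{enumerate}
\end{lem}

\begin{proof}
Over a finite extension of $F(C)$, choose a trivialization of $E$ in which the semisimple part $\vartheta_s$ of $\theta/du$ lies in $\ft$. Let $M\ne G$ be its centralizer. We may assume that the nilpotent part lies in the span of the positive root spaces of $M$. Spread this out over a curve $\widetilde C$, \'etale over $C^\circ$, on which $\alpha(\vartheta_s)$ is invertible for all roots outside $M$. Lemma \ref{l:point} gives $K$, $x_0$ and $e_0$, and (i) holds.

Choose a $\mathbb Q$-linear map $\ell:K\to\mathbb Q$ that vanishes on none of the non-zero numbers $\alpha(\vartheta_0)$. Put $\mu=(1\otimes\ell)(\vartheta_0)\in X_*(T)\otimes\mathbb Q$, and scale $\ell$ to make $\mu$ integral. Since $\langle\alpha,\mu\rangle=\ell(\alpha(\vartheta_0))$, the centralizer of $\mu$ is $M$. Let the roots of $U$ be the positive roots of $M$ together with the roots that are negative on $\mu$.

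Finally, $\ell((\vartheta_0,\mu'))=(\mu,\mu')$ for every cocharacter $\mu'$. This gives (ii) and (iii), because $(\mu,\mu)>0$, and $(\mu,\mu')<(\mu,\mu)$ for $\mu'\neq\mu$ in $\conv(W\mu)$.
\end{proof}

Let $y_0'$ be the modification of $y_0$ with frame $e_0'=e_0t^{-\mu}$. We get a point $z_0=(x_0,y_0,y_0')$ of the open stratum of $Z=Z^\mu_K$. Since $t^\mu$ centralizes $\vartheta$, the field $\theta$ is also a Higgs field at $y_0'$, equal to $\vartheta\,dt$ in the frame $e'_0$. Identify $T_{x_0}X_K$ with $K$ by means of $u$. Define a covector on $X_K\times Y$ at $q(z_0)$ by
\[
\eta_0=(\tau_0,\theta),\qquad\tau_0(c)=-\Tr_{K/F}\bigl(c\,(\vartheta_0,\mu)\bigr).
\]
By (ii), $\tau_0\ne0$. Fix product coordinates on $X_K\times Y$ near $q(z_0)$.

\subsection{Proof of Theorem \ref{t:wf}}
Let $p_*$ denote integration along the fibers of $p$ against $\kappa\,dx\,dm$. By \eqref{e:kernel}, a test function $g$ on $X_K\times Y$ satisfies
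\begin{equation}\label{e:avg}
p_*q^*g=\int H^\mu_x\bigl(g(x,\cdot)\bigr)\,dx .
\end{equation}
The theorem follows from two propositions.

\begin{prop}[see \S\ref{ss:away}]\label{p:away}
Let $B$ be a compact open neighborhood of $z_0$. For every small ball $B'\ni q(z_0)$,
\[
p_*\bigl((1-1_B)\,q^*w_{B',\lambda\eta}\bigr)=0\qquad\text{for }\eta\text{ near }\eta_0,\ |\lambda|\gg0 .
\]
\end{prop}

\begin{prop}[see \S\ref{ss:at}]\label{p:at}
At $z_0$ we have $q^*\eta_0=p^*\theta$, and $z_0$ is non-degenerate.
\end{prop}

\begin{proof}[Proof of Theorem \ref{t:wf}]
By Lemma \ref{l:basic}(ii), $WF(\Phi_Y)$ consists of Higgs fields. We must show that $\Phi_Y$ is smooth at $(y_0,\theta)$. By Lemma \ref{l:basic}(i) we may enlarge $D$, and then $\cU$, so that $Y$ contains all the modifications involved.

If $B'$ is small, then $\Phi\circ H^\mu_x$ is independent of $x$ on the projection of $B'$. Since $\tau_0\ne0$, formula \eqref{e:avg} gives $\Phi_Y(p_*q^*w_{B',\lambda\eta})=0$ for $\eta$ near $\eta_0$ and $|\lambda|\gg0$. By Proposition \ref{p:away}, $q_*(1_B\,p^*\Phi_Y)$ is therefore smooth at $\eta_0$ for every small $B$. Now apply Propositions \ref{p:at} and \ref{p:radon}. The assertion on Hecke-finite distributions follows from Lemma \ref{l:lisse}.
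\end{proof}

\subsection{Proof of Proposition \ref{p:away}}\label{ss:away}
Let $z=(x_0,y,y_0')$ be any point of the fiber of $q$ through $z_0$. By Lemma \ref{l:MV}, $y$ has a frame $e=e_0'h$ with $h=nt^{\mu'}$, where $n\in U(K((t)))$ and $\mu'\in\conv(W\mu)$. Moreover, $\mu'=\mu$ only if $z=z_0$. For $z=z_0$ we take $h=t^\mu$.

For $c\in K$ define a first order deformation $\delta_c$ of $z$ as follows. Keep $y$ and $e$ fixed, move $u(x_0)$ to $u(x_0)+\eps c$, and let the second bundle be the modification with frame
\[
e\,h(t-\eps c)^{-1}=e_0'\bigl(1+\eps c\,\dot hh^{-1}\bigr),\qquad\dot h=dh/dt .
\]
We have $\dot hh^{-1}\in\mu'/t+\fu(K((t)))$, and $\vartheta$ is orthogonal to $\fu$. So \eqref{e:serre} gives
\begin{equation}\label{e:xder}
\langle\eta_0,dq(\delta_c)\rangle=\Tr_{K/F}\bigl(c\,(\vartheta_0,\mu'-\mu)\bigr).
\end{equation}

Now let $z\ne z_0$. By Lemma \ref{l:normal}(iii), the linear form \eqref{e:xder} in $c$ is non-zero. The frames on a fixed infinitesimal neighborhood of $x$ form a smooth torsor over $X_K\times Y$. Choose an analytic section of it near $(x_0,y)$ that agrees with $e$ to first order in the direction of $X_K$. In the resulting identification of $Z$ with $O\times\Sigma$, the $\delta_c$ are the derivatives at $z$ in the variable $x$.

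Hence the function $\langle\eta,q(x,y,m)\rangle$ has non-zero $x$-derivative at $(z,\eta_0)$. Locally it is the restriction of an analytic function of all the variables, with $\Sigma$ embedded in an affine space. So the estimate of Lemma \ref{l:int} holds in the variable $x$, uniformly near $(z,\eta_0)$. We obtain a neighborhood $B_z$ of $z$ such that, for every test function $a$ on $B_z$,
\[
\int a\,\kappa\,\psi\bigl(\lambda\langle\eta,q(x,y,m)\rangle\bigr)\,dx=0
\]
for all $y,m$, all $\eta$ near $\eta_0$, and $|\lambda|\gg0$.

Since $q$ is proper, finitely many of the $B_z$ cover $q^{-1}(B')\setminus B$ when $B'$ is small. Take a partition of this set into compact open subsets subordinate to the cover, and integrate over $m$. \qed

\subsection{Proof of Proposition \ref{p:at}}\label{ss:at}
Put $\Lambda=\fg(K[[t]])$ and $\Lambda'=\Ad(t^{-\mu})\Lambda$. For an infinitesimal loop $k$, let $z(k)$ be the point of $Z$ over $x_0$ whose two bundles have frames $e_0k$ and $e_0kt^{-\mu}$. For $a\in\fg(K((t)))$, let $z_a$ be the tangent vector $z(1+\eps a)$. Since $t^\mu$ centralizes $\vartheta$,
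\begin{equation}\label{e:za}
\langle q^*\eta_0,z_a\rangle=\Tr_{K/F}\Res\,(\vartheta,a)\,dt=\langle p^*\theta,z_a\rangle .
\end{equation}

The space $\ker d_{z_0}p$ is spanned by the $\delta_c$ and by the $z_a$ with $a\in\Lambda$. By \eqref{e:xder} and \eqref{e:za}, $q^*\eta_0$ vanishes on it, so $q^*\eta_0=p^*\xi$ for some $\xi$. By $L_D$-equivariance, $\xi$ is a Higgs field. By \eqref{e:za}, it has the same expansion at $x_0$ as $\theta$. Thus $\xi=\theta$.

Next, $\ker d_{z_0}q=\{z_b:b\in\Lambda'\}$, and $z_b=0$ for $b\in\Lambda\cap\Lambda'$. Let $\sigma=\langle\eta_0,q(\cdot)\rangle$, $b\in\Lambda'$ and $a\in\Lambda$. The derivative of $d\sigma|_{\ker dp}$ along $z_b$, evaluated on $z_a$, is the coefficient of $\eps_1\eps_2$ in $\sigma(z(k))$, where
\[
k=(1+\eps_1b)(1+\eps_2a)=\bigl(1+\eps_2a+\eps_1\eps_2[b,a]\bigr)(1+\eps_1b),\qquad\eps_1^2=\eps_2^2=0 .
\]
The last factor does not change $q(z(k))$. By \eqref{e:za}, the coefficient is therefore
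\[
\Tr_{K/F}\Res\,(\vartheta,[b,a])\,dt=\Tr_{K/F}\Res\,([\vartheta,b],a)\,dt .
\]

Suppose that it vanishes for all $a\in\Lambda$. Then $[\vartheta,b]\in\Lambda$. Decompose $b$ according to $\fg=\fm\oplus\fm^\perp$. The first component lies in $\Lambda$, because $t^\mu$ centralizes $\fm$. The second lies in $\Lambda$, because $\ad\vartheta$ is invertible on $\fm^\perp(K[[t]])$ by Lemma \ref{l:normal}(i). Hence $z_b=0$, and $z_0$ is non-degenerate. \qed

\section{Finite generation and the proof of Theorems \ref{t:mult} and \ref{t:fg}}\label{s:fin}

\subsection{Proof of the theorems}
Fix a closed point $x\in C^\circ$, of degree $d$. For each simple root $\alpha$, fix a cocharacter $\mu_\alpha$ that is a positive multiple of the corresponding fundamental coweight. Let $\bT_0$ be the unital algebra generated by the operators $H_x^{-\mu_\alpha}$. Let $\cS^{\le\nu}\subset\cS$ be the image of $\cS(Y)$, for a chart $Y$ over $\Bun^{\le\nu}$. We need three geometric statements.

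\begin{prop}[see \S\ref{ss:cusp}]\label{p:cusp}
For all large $k$ we have $\cS=\bT_0\,\cS^{\le k\rho}$.
\end{prop}

\begin{prop}[see \S\ref{ss:contract}]\label{p:contract}
Let $k$ be large, and let $Y$ be a chart over $\Bun^{\le k\rho}$. Then the closure in $T^*Y$ of the $\Gamma$-orbit of any nilpotent Higgs field meets the zero section.
\end{prop}

\begin{prop}[see \S\ref{ss:compact}]\label{p:compact}
If $Y$ is a chart over $\Bun^{\le k\rho}$, then $Y=\Gamma\Omega$ for a compact set $\Omega$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{t:fg}]
Let $\Phi:\cS\to Q$ be the projection, and let $Y$ be a chart over $\Bun^{\le k\rho}$ with $k$ large. The map $\Phi_Y$ is $\Gamma$-equivariant, with $L_D$ acting trivially on $Q$. By Theorem \ref{t:wf} and Propositions \ref{p:contract} and \ref{p:compact}, it satisfies the hypotheses of Theorem \ref{t:crit}. So $\Phi(\cS^{\le k\rho})$ is finitely generated over $G_A$. By Proposition \ref{p:cusp}, it generates $Q$ over $\bT_0$.
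\end{proof}

\begin{proof}[Proof of Theorem \ref{t:mult}]
By Lemma \ref{l:lisse}, Theorem \ref{t:fg} applies to $\cS/I\cS$. The algebra $\bT_0$ acts on this space through a finite-dimensional quotient, so the space is finitely generated over $G_A$. A finite set of generators is fixed by a compact open subgroup $J$. A map to $\pi$ is determined by its values on the generators, and these lie in the finite-dimensional space $\pi^J$. This gives (i), and (ii) is a special case.
\end{proof}

\subsection{Proof of Proposition \ref{p:cusp}}\label{ss:cusp}
Since $G$ is semisimple, all but finitely many types $\nu$ satisfy $\langle\alpha,\nu\rangle>d\langle\alpha,\mu_\alpha\rangle$ for some simple root $\alpha$. Choose $k$ so that the exceptions are $\le k\rho$. For any other $\nu$, choose such an $\alpha$ and put
\[
\mu=\mu_\alpha,\qquad\nu'=\nu-d\mu,\qquad H=H_x^{-\mu}.
\]
Then $\nu'<\nu$, and $\nu'$ is dominant with the same centralizer as $\nu$. By induction on $\nu$, it suffices to prove that
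\begin{equation}\label{e:cusp}
\cS^{\le\nu}\subset H\cS^{\le\nu'}+\sum_{\nu''<\nu}\cS^{\le\nu''},
\end{equation}
where the sum is over types. Let $Y$ be a chart over $\Bun^{\le\nu}$. Let $Y'\subset Y$ be the open part of type $\le\nu'$, and $Y^\nu\subset Y$ the closed part of type $\nu$. Let $Z'$ be the correspondence of $H$, restricted to $p'(z)\in Y'$, and put $Z^\nu=Z'\cap p^{-1}(Y^\nu)$.

\emph{Step 1. We have $p(Z')\subset Y$, and $p'$ is injective on $Z^\nu$.}
We may work over $\overline F$. Let $(E,E')\in Z'$. Let $E_P$ be the canonical reduction of $E$, let $M$ be the Levi subgroup of $P$, and let $E'_P$ be the reduction of $E'$ that agrees with $E_P$ away from $x$. At each of the $d$ points over $x$, choose a frame $e_i'$ of $E_P'$. By Lemma \ref{l:MV} for the standard Borel subgroup, $E$ has frames $e_i'n_it^{-\mu_i}$ with $\mu_i\in\conv(W\mu)$. These are frames of $E_P$. Writing a bar for the average over $W_M$, we get
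\[
\nu(E)=\operatorname{sl}(E_P')+\sum_i\bar\mu_i\le\nu(E')+d\mu\le\nu .
\]

Suppose that $\nu(E)=\nu$. Then $\operatorname{sl}(E'_P)=\nu(E')=\nu'$, so $E'_P$ is the canonical reduction of $E'$. Also $\bar\mu_i=\mu$, and hence $\mu_i=\mu$, because $\mu$ is an extreme point of $\conv(W\mu)$. By Lemma \ref{l:MV}, $E$ is the modification with frames $e_i't^{-\mu}$. So the point of $Z^\nu$ is determined by $E'$.

\emph{Step 2. Every $F$-point of $Y^\nu$ lifts to an $F$-point of $Z^\nu$ in the open stratum.}
Let $E_P$ be the canonical reduction. Over the formal disc at $x$ it reduces to $M$, since the unipotent radical has no cohomology there. The cocharacter $\mu$ is central in $M$, so this reduction defines a modification by $t^\mu$ over $F$. The new Levi bundle is a central twist of the old one. It is therefore semistable, of slope $\nu'$, and the new $G$-bundle has type $\nu'$.

\emph{Step 3. Proof of \eqref{e:cusp}.}
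The map $p':Z^\nu\to Y'$ is proper and injective, hence a closed embedding on $F$-points. So every test function on $Z^\nu$ is the pull-back of one on $Y'$. Take a point as in Step 2, and a small neighborhood $B_1\times B_2$ of it in $Z'$ on which $p$ is the first projection. Choose $f\in\cS(Y')$ whose pull-back to $Z^\nu$ is the characteristic function of $Z^\nu\cap(B_1\times B_2)$. Then $(Hf)|_{Y^\nu}$ is a positive multiple of the characteristic function of $B_1\cap Y^\nu$.

Here $B_1$ is any sufficiently small compact open neighborhood of any point of $Y^\nu$. The same construction works for its compact open subsets. So $H\cS(Y')$ restricts onto the space of test functions on $Y^\nu$. A test function that vanishes on $Y^\nu$ is supported on bundles of smaller type. \qed

\subsection{Proof of Proposition \ref{p:contract}}\label{ss:contract}

\begin{lem}\label{l:degen}
Let $Y$ be a chart over $\cU$, and let $(y,\theta)\in T^*Y$ be a Higgs bundle that reduces over $F$ to a standard parabolic $P$. Let $(E_0,\theta_0)$ be the Higgs $G$-bundle obtained from the reduction through $P\to M\to G$. If $E_0\in\cU$, then the closure of $\Gamma(y,\theta)$ contains a point over $(E_0,\theta_0)$.
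\end{lem}

\begin{proof}
Conjugation by a suitable central cocharacter of $M$ contracts $P$ onto $M$. This gives a family of Higgs bundles over $\mathbb A^1$ with fiber $(E_0,\theta_0)$ at $0$, and with the original Higgs bundle as fiber at every point of $F^\times$. Pull back the torsor $Y\to\cU$ to $\mathbb A^1$. By Hensel's lemma, the isomorphism class of its fiber is locally constant on $F$. So the fiber at $0$ has an $F$-point. An analytic section through this point gives the required limit.
\end{proof}

Let $(E,\theta)$ be a nilpotent Higgs bundle of type $\nu\le k\rho$. Put $c=\max(0,\deg\omega_C(A))$. In this subsection, \emph{bounded} means bounded in terms of $G$ and $c$ only.

\emph{Step 1. Degeneration to a Levi subgroup.}
Let $P$ be the standard parabolic whose Levi subgroup $M$ has the simple roots $\alpha$ with $\langle\alpha,\nu\rangle\le c$. The canonical reduction of $E$ induces a reduction $E_P$. All slopes of $(\fg/\fp)_{E_P}$ are less than $-c$, so $\theta$ takes values in $\fp_{E_P}$. Let $(E_M,\theta_M)$ be the induced Higgs $M$-bundle. Its extension to $G$ still has type $\nu$. By Lemma \ref{l:degen}, we may replace $(E,\theta)$ by this extension. The field $\theta_M$ is nilpotent, and the slopes of $\fm_{E_M}$ are bounded.

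\emph{Step 2. The Jacobson--Morozov reduction.}
At the generic point, $\theta_M$ defines its Jacobson--Morozov filtration. This extends to a reduction of $E_M$ to a standard parabolic $P_1\subset M$, with $\theta_M$ in the nilradical. Let $E_1$ be the $M$-bundle obtained through $P_1\to M_1\to M$, where $M_1$ is the Levi subgroup of $P_1$. By Lemma \ref{l:degen}, it is enough to show that $E_1\times^MG$ has type $\le k\rho$.

We have $\fm_{E_1}=\bigoplus\cG_i$, where the $\cG_i$ are the graded pieces of the filtration of $\fm_{E_M}$, and $\cG_{-i}\cong\cG_i^*$. For $i\ge0$, the map
\[
(\ad\theta_M)^i:\cG_{-i}\to\cG_i\otimes\omega_C(A)^{\otimes i}
\]
is generically an isomorphism. Hence $2\deg\cG_i\ge-ic\operatorname{rk}\cG_i$.

Let $\cG'\subset\cG_i$ be a subbundle, with $i\ge0$. Its preimage is a subbundle of $\fm_{E_M}$ of degree $\deg\cG'+\sum_{j>i}\deg\cG_j$. So $\deg\cG'$ is bounded above. Together with the lower bound on $\deg\cG_i$, this bounds all Harder--Narasimhan slopes of $\cG_i$. By duality the same holds for $i<0$.

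Let $\nu_1$ be the type of the $M$-bundle $E_1$. We have shown that the roots of $M$ are bounded on $\nu_1$. The $W_M$-averages of $\nu_1$ and of $\nu$ both equal the slope $\bar\nu$ of $E_M$. Thus $\nu_1-\bar\nu$ is a bounded vector in the span of the coroots of $M$.

\emph{Step 3. Convexity.}
A dominant vector is $\le k\rho$ if and only if it lies in
\[
\Pi=\conv(Wk\rho)=\sum_{\alpha>0}\left[-\tfrac k2,\tfrac k2\right]\alpha^\vee .
\]
Write $\Pi=\Pi_M+\Pi'$, where $\Pi_M$ is the sum over the positive roots of $M$, and $\Pi'$ is the sum over the other positive roots. Averaging over $W_M$ annihilates $\Pi_M$ and maps $\Pi'$ into itself. Since $\nu\in\Pi$, we get $\bar\nu\in\Pi'$. By Step 2, $\nu_1-\bar\nu\in\Pi_M$ once $k$ is large in terms of $G$ and $c$. So $\nu_1\in\Pi$. The type of $E_1\times^MG$ is the dominant conjugate of $\nu_1$, and hence is $\le k\rho$. \qed

\subsection{Proof of Proposition \ref{p:compact}}\label{ss:compact}

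\begin{lem}\label{l:git}
Let $L=\mathrm{GL}_n$ act on an affine $F$-scheme $R$ of finite type. The preimage in $R(F)$ of a compact subset of $(R/\!/L)(F)$ is the $L(F)$-saturation of a compact set.
\end{lem}

\begin{proof}
Embed $R$ as a closed subscheme of a representation, and let $f_i$ be homogeneous generators of its invariants. The unit vectors that have minimal norm in their $L(F)$-orbit form a compact set. By the rational Hilbert--Mumford criterion \cite[Corollary 4.3]{Kem}, this set misses the null cone. So there is $\eps>0$ such that $\max_i|f_i(v)|^{1/\deg f_i}\ge\eps|v|$ for every $v$ of minimal norm in its orbit.

The $f_i$ are bounded on our preimage. Hence each sufficiently long vector in it can be shortened by $L(F)$. Since the norm is discrete, finitely many steps bring it into a fixed ball.
\end{proof}

For a quotient stack $\mathcal Y=[R/\mathrm{GL}_n]$, give the set $|\mathcal Y(F)|=R(F)/\mathrm{GL}_n(F)$ the quotient topology. This topology is independent of the presentation, morphisms are continuous, and smooth morphisms are open \cite[\S2]{Ces}.

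Let $\mathcal Y$ be the stack of semistable $M$-bundles of a fixed slope. It is a quotient stack of finite type with a projective good moduli space; see \cite{Ram}, and \cite[\S8]{AHH} for an arbitrary base field of characteristic zero. The map from $R$ to this moduli space is affine, and is locally of the form $R'\to R'/\!/\mathrm{GL}_n$. By Lemma \ref{l:git}, $|\mathcal Y(F)|$ is quasi-compact.

Let $\cU=\Bun^{\le k\rho}$. The closure of any point of $|\cU(F)|$ contains the bundle induced from the Levi bundle of its canonical reduction, by the contraction used in Lemma \ref{l:degen}. These induced bundles lie in the images of finitely many spaces $|\mathcal Y(F)|$. An open set that contains those images is therefore all of $|\cU(F)|$. So $|\cU(F)|$ is quasi-compact.

The map $Y(F)\to|\cU(F)|$ is open, and its non-empty fibers are the $\Gamma$-orbits. Its image is closed, since the isomorphism class of $E|_A$ is locally constant. Hence the images of finitely many compact open subsets of $Y(F)$ cover it. \qed

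\section{Proofs of the applications}\label{s:app}

\begin{proof}[Proof of Corollary \ref{c:smooth}]
Combine Theorem \ref{t:wf} with Lemma \ref{l:basic}(iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:meas}]
The stable locus is Zariski open and dense. So an eigenfunction $\varphi$ defines an invariant half-density almost everywhere on each chart, and by Fubini's theorem its pairings may be computed there. We show that it is integrable near every point $y$ of a chart.

Let $E$ be the bundle of $y$. By Lemma \ref{l:point}, $E$ has a frame $e$ at some $x\in X_K$. The map $\fg(K((t)))\to H^1(C,\fg_E)$ is onto, and its source is spanned by nilpotent elements. Choose nilpotent $a_1,\dots,a_n$ whose images span the target over $F$. The frames $e\prod\exp(c_ia_i)$ define a morphism $\mathbb A^n\to\Bun_G$ that is smooth at $0$. So some $c\in F^n$ gives a stable modification of $E$. Take $\mu$ to be its exact relative position. Then there is a test half-density $f\ge0$, supported on stable bundles, such that $H^\mu_xf$ is positive near $y$. Since $\int|\varphi|\,H^\mu_xf<\infty$, the half-density $\varphi$ is integrable near $y$.

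Thus $\varphi$ defines an element of $\cS^*$, which determines $\varphi$ almost everywhere. By Fubini's theorem, each $\varphi\circ H^\mu_x$ is again locally integrable. It equals $\beta(x,\mu)\varphi$ on the stable locus, and hence almost everywhere. So $\varphi$ is an eigendistribution, and Theorem \ref{t:mult} and Corollary \ref{c:smooth} apply.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:dense}]
Let $\Phi:\cS\to\pi$ be equivariant and Hecke-lisse, and put $Q=\cS/\{f:\Phi(\bT f)=0\}$. Since $\bT$ is commutative, the projection to $Q$ is Hecke-lisse. By Theorem \ref{t:fg} and admissibility, the space of coinvariants $N=(Q\otimes\widetilde\pi)_{G_A}$ is a finitely generated $\bT_0$-module. Its dual is $\Hom_{G_A}(Q,\pi)$, which contains $\Phi$.

We conclude as in \cite[\S4]{AGS}. For a maximal ideal $\mathfrak n\subset\bT_0$, the subspaces $\mathfrak n^iN$ are $\bT$-stable and have finite codimension. By the Artin--Rees lemma, their intersection over all $\mathfrak n$ and $i$ is zero. So the Hecke-finite functionals separate the points of $N$, and are therefore weakly dense in $N^*$.
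\end{proof}

\end{document}
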